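\documentclass[letterpaper,12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\sSet}{\mathbf{sSet}}
\newcommand{\Ho}[1]{\mathrm{Ho}({#1})}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\ip}[1]{\langle #1 \rangle}

\begin{document}
\title{\'Etale Homotopy Types and Finite Complexes}
\author{Claude}
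\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \'etale homotopy type of a smooth projective variety in characteristic $p$ is,
away from $p$, the completion of a finite complex whenever the variety lifts to
characteristic zero. Whether this persists without a lifting is decided here in every
dimension and every characteristic. There is a surface whose pro-$\ell$ fundamental
group is not the pro-$\ell$ completion of any finitely generated group, and there is a
simply connected threefold whose pro-$\ell$ homotopy type is not the completion of any
complex of finite type. Both statements hold for every $\ell \neq p$, and from
dimension five on there are rational counterexamples. A simply connected surface, by
contrast, always has the prime-to-$p$ homotopy type of a closed smooth $4$-manifold.
This is deduced from the existence, for any smooth projective $X$ of even dimension
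$n$, of one unimodular lattice $M$ with isometries
\begin{displaymath}
M \otimes \Z_\ell \cong H^n(X, \Z_\ell)/\mathrm{torsion}
\end{displaymath}
for all $\ell \neq p$. No conjecture on algebraic cycles is assumed.
\end{abstract}

\section{Introduction}

In the theory of Artin and Mazur (\cite{AM}), the hypercovers of a geometrically
pointed connected scheme $X$ give rise to a pro-object $T(X)$ of $\Ho{\sSet_\ast}$,
the \emph{\'etale homotopy type} of $X$. Friedlander extended the construction to
simplicial schemes by means of bisimplicial hypercovers (\cite{Friedlander}), and
Misamore proved that ordinary and bisimplicial hypercovers give pro-isomorphic results
(\cite{Misamore}). So there is only one homotopy type to study, and one would like to
know what sort of object it is. For a complex variety the comparison theorem says that
its profinite completion is that of the finite complex $X(\C)$ ($12.9$, \cite{AM}). For
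a smooth proper variety in characteristic $p$ which lifts to characteristic zero, the
same is true after completing away from $p$ ($12.13$, \cite{AM}). Serre showed that
liftings need not exist (\cite{Serre}), and then there is no evident finite complex to
compare with.

One may still ask whether such a complex exists. Hu and Zhang met this question in
carrying out Sullivan's program of treating varieties in characteristic $p$ as
$\ell$-adic manifolds, and gave a criterion for it in the simply connected case
(\cite{HZ}). It is Question $0.7$ of Hu and Wang (\cite{HW}), who relate it to descent
of the $\ell$-adic cochain algebra to $\Q$, and who observe that finiteness properties
of a completed homotopy type do not by themselves produce a finite complex. For the
fundamental group, Esnault, Shusterman and Srinivas proved finite presentation as a
profinite group (\cite{EShS}). Esnault, Srinivas and Stix then found varieties for
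which no finitely generated group accounts for the prime-to-$p$ completions of
\emph{all open subgroups} of $\pi_1$ at once (\cite{ESS}). Their obstruction is the
irrationality of a representation of a covering group. It does not decide whether the
pro-$\ell$ or prime-to-$p$ quotient of $\pi_1$ is itself a completion, and it is empty
for simply connected varieties.

The question is answered here (Theorem \ref{mainthm}). The table records whether every
smooth projective variety of the given kind has the prime-to-$p$ homotopy type of a
finite complex; it is the same for all $p$.
\begin{displaymath}
\begin{array}{l|ccc}
 & \dim X = 1 & \dim X = 2 & \dim X \geq 3 \\ \hline
\text{arbitrary } X & \text{yes} & \text{no} & \text{no} \\
\text{simply connected } X & \text{yes} & \text{yes} & \text{no}
\end{array}
\end{displaymath}
The first column is classical. Each negative entry is witnessed by one variety which
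fails at every prime $\ell \neq p$ separately, even if complexes of finite type are
allowed. In the first row the failure already occurs in the maximal pro-$\ell$ quotient
of the fundamental group.

The positive entry for surfaces rests on Theorem \ref{lattice}, which says that the
$\ell$-adic intersection forms of a variety of any even dimension all come from one
unimodular lattice over $\Z$. Invariants of these forms have been studied by Saito
(\cite{Saito}). The argument below adapts the classical description of the intersection
form by Lefschetz thimbles and a triangular Seifert matrix. In characteristic $p$ the
entries of this matrix are not known to be rational, but its diagonal entries are
$\pm 1$, and that is enough.

The counterexamples combine two older ideas. One is Serre's observation that the
endomorphisms of a supersingular elliptic curve cannot act on a two-dimensional rational
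vector space (cf. \cite{Crystals}). The other is Voisin's method of making a cohomology
ring remember endomorphisms by blowing up, with a Kummer quotient to kill the fundamental
group (\cite{Voisin}). Blowing up does not change $\pi_1$, so the surface of Proposition
\ref{surface} uses maps to curves of higher genus instead; van Dobben de Bruyn used such
maps together with Serre's observation to obstruct liftings (\cite{vDdB}). A
supersingular abelian variety is of no use in the Kummer construction, because all of
its $H^2$ is algebraic. The threefold of Proposition \ref{threefold} starts instead from
an abelian threefold with slopes $1/3$ and $2/3$, whose N\'eron--Severi group is too
large to act rationally on the transcendental part of $H^2$.

\section{Completions and rational structures} \label{sectrat}

Fix an algebraically closed field $k$ of characteristic $p > 0$. A \emph{variety} will
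be a smooth projective connected $k$-scheme, $\ell$ will be a prime different from $p$,
and $\Omega$ will be an algebraic closure of $\Q_\ell$. Base points are suppressed. Tate
twists are trivialized by choosing a compatible system of primitive roots of unity of
order prime to $p$.

For a connected pro-object $T$ of $\Ho{\sSet_\ast}$, write $T^\ell$ and $T^{p'}$ for its
completions with respect to finite $\ell$-groups and finite groups of order prime to $p$
(\S$3$, \cite{AM}). The same notation is used for groups. \emph{Weak equivalence} is
meant in the sense of \S$4$, \cite{AM}. One has $\pi_1(T^\ell) = (\pi_1 T)^\ell$, and
$T \to T^\ell$ is an isomorphism on cohomology with coefficients in a finite abelian
$\ell$-group. For $T = T(X)$ these invariants are the pro-$\ell$ \'etale fundamental
group and the \'etale cohomology of $X$ (\S\S$9$--$10$, \cite{AM}).

Say that a variety $X$ is \emph{topological} if $T(X)^{p'}$ is weakly equivalent to
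$Y^{p'}$ for some finite complex $Y$. Say that $X$ is \emph{topological at $\ell$} if
$T(X)^\ell$ is weakly equivalent to $Y^\ell$ for some connected CW complex $Y$ with
finitely many cells in each dimension. The first property implies the second for every
$\ell$.

\begin{lem} \label{necessary}
If $X$ is topological at $\ell$ then $\pi_1(X)^\ell$ is the pro-$\ell$ completion of a
finitely generated group, and $H^\ast(X, \Omega) \cong R \otimes_\Q \Omega$ for some
graded $\Q$-algebra $R$.
\end{lem}
\begin{proof}
With $Y$ as in the definition one has $\pi_1(X)^\ell \cong \pi_1(Y)^\ell$, and there are
compatible ring isomorphisms $H^\ast(X, \Z/\ell^r) \cong H^\ast(Y, \Z/\ell^r)$. Since $Y$
has finite type, the limit of the latter rings is $H^\ast(Y, \Z) \otimes \Z_\ell$. Take
$R = H^\ast(Y, \Q)$.
\end{proof}

A \emph{rational structure} on a finite-dimensional $\Omega$-vector space $H$ is a
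$\Q$-subspace $H_0$ with $H_0 \otimes_\Q \Omega = H$. The group $\Aut(\Omega)$ of all
field automorphisms then acts semilinearly on $H$ with fixed vectors $H_0$, and it acts
on the dual of $H$ and on its tensor powers. A subset is \emph{stable} if it is preserved
by this action. A stable subspace inherits a rational structure, since its reduced
echelon basis is fixed. Both counterexamples end with the following form of Serre's
observation.

\begin{lem} \label{serre}
Suppose $H \neq 0$ has a rational structure, and let $L \subset \End_\Omega(H)$ be a
$\Q$-subspace whose nonzero elements are invertible and commute with $\Aut(\Omega)$. Then
$\dim_\Q L \leq \dim_\Omega H$.
\end{lem}
\begin{proof}
The elements of $L$ preserve $H_0$, and evaluation at a nonzero vector of $H_0$ embeds
$L$ in $H_0$.
\end{proof}

In degree one the fundamental group alone supplies a rational structure:

\begin{lem} \label{heis}
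Suppose $X$ is a variety and $\pi_1(X)^\ell \cong \Gamma^\ell$ for a finitely generated
group $\Gamma$. Then $H^1(X, \Omega)$ has a rational structure for which the set of pairs
$(v, w)$ with $v \cup w = 0$ is stable.
\end{lem}
\begin{proof}
Let $\Lambda \subset \Omega$ be a finite extension of $\Q_\ell$, and let $G$ be either
the additive group $\Lambda$ or the group of upper unitriangular $3 \times 3$ matrices
over $\Lambda$. Compact subgroups of $G$ are pro-$\ell$, and finitely generated subgroups
have compact closure. So continuous homomorphisms $\pi_1(X) \to G$ correspond to
homomorphisms $\Gamma \to G$. The first choice of $G$ gives
$H^1(X, \Omega) = \Hom(\Gamma, \Q) \otimes \Omega$.

A pair $(v, w)$ of characters with values in $\Lambda$ is the superdiagonal of a
unitriangular representation exactly when $v \cup w$ vanishes in group cohomology. The
map $H^2_{\mathrm{cont}}(\pi_1(X), \Lambda) \to H^2(X, \Lambda)$ is injective, as one
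sees from the case of finite coefficients by passing to the limit. Thus $v \cup w$
vanishes on $X$ if and only if it vanishes in
$H^2(\Gamma, \Omega) = \Hom(H_2(\Gamma, \Z), \Omega)$, and the latter condition is
preserved by $\Aut(\Omega)$.
\end{proof}

\section{The intersection form of a variety}

Determinants of bilinear forms are taken modulo squares. The aim is to show that the
determinant of the $\ell$-adic intersection form is a sign which does not depend on
$\ell$. Two preliminary calculations are needed.

\begin{lem} \label{linalg}
Let $S$ be a nondegenerate bilinear form on a finite-dimensional vector space $L$, and
let $Z$ be a subspace with $S(z, x) = S(x, z)$ for all $z \in Z$ and $x \in L$. Let $R$
be the radical of $S$ on $Z$. Then $\dim R \leq \dim L/Z$, and if equality holds then the
form induced on $Z/R$ has determinant $(-1)^{\dim R} \det S$.
\end{lem}
\begin{proof}
The pairing $R \times L/Z$ is nondegenerate in the first variable, which gives the
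inequality. If equality holds then the matrix of $S$ in a basis adapted to
$R \subset Z \subset L$ is
\begin{displaymath}
\begin{pmatrix} 0 & 0 & P \\ 0 & G & \ast \\ P^t & \ast & \ast \end{pmatrix}
\end{displaymath}
with $P$ square and $G$ the matrix of the form on $Z/R$. Its determinant is
$(-1)^{\dim R} (\det P)^2 \det G$.
\end{proof}

Let $j: U \to S^2$ be the complement of points $s_1, \dots, s_m$ in the oriented sphere.
Choose a point $b \in U$ and arcs $\rho_i$ from $b$ to $s_i$ which meet only at $b$,
numbered in the order in which they leave $b$.

\begin{lem} \label{thimbles}
Let $\mc{V}$ be a local system of symplectic spaces on $U$ over a field of characteristic
zero, with stalk $V$ at $b$. Suppose that the monodromy around $s_i$ along $\rho_i$ is
\begin{displaymath}
T_i(x) = x + c \ip{x, \delta_i} \delta_i,
\end{displaymath}
where $c = \pm 1$ and the $\delta_i$ are nonzero vectors spanning $V$. Then the cup
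product form on $H^1(S^2, j_\ast \mc{V})$ has determinant $\pm 1$, with a sign depending
only on $c$ and $m$.
\end{lem}
\begin{proof}
The monodromy has no invariants, so it has no coinvariants. The stalk of $j_\ast \mc{V}$
at $s_i$ has codimension one in $V$. An Euler characteristic count therefore gives
$H \deq H^1(S^2, j_\ast \mc{V})$ dimension $m - 2 \dim V$. Poincar\'e duality identifies
$H$ with the image of $H_1(U, \mc{V})$ in locally finite homology, and up to a universal
sign it identifies the cup product with the intersection pairing.

Let $L$ have basis $e_1, \dots, e_m$, and let $Z$ be the kernel of the surjection
$\partial: L \to V$ sending $e_i$ to $\delta_i$. For $a \in Z$ the locally finite chain
$\theta(a) = \sum a_i\, \rho_i \otimes \delta_i$ is a cycle. Choose $y_i$ with
$c \ip{y_i, \delta_i} = 1$, so that $T_i y_i - y_i = \delta_i$. The part of
$\rho_i \otimes \delta_i$ inside a small circle about $s_i$ may be replaced by that circle
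with coefficient $-y_i$, since the difference bounds the slit punctured disc with
coefficient $y_i$. Thus $\theta(a)$ is homologous to a compact cycle, and $\theta$
defines a map $Z \to H$.

To intersect this compact cycle with $\theta(a')$, move the arcs of $\theta(a')$ to
parallel arcs $\rho'_j$ which start at a point beside $b$. This can be done so that
$\rho_i$ crosses $\rho'_j$ once, near $b$, if $i > j$, and does not meet it otherwise.
The circle about $s_i$ meets only $\rho'_i$, and does so once. Hence
$\theta(a) \cup \theta(a') = S(a, a')$, where $S$ is the form on $L$ given by
\begin{displaymath}
S(e_i, e_j) = \begin{cases}
\eta \ip{\delta_i, \delta_j} & i > j, \\
\eta' c & i = j, \\
0 & i < j
\end{cases}
\end{displaymath}
for universal signs $\eta$ and $\eta'$. One has $\det S = (\eta' c)^m$ and
$S(x, y) - S(y, x) = \eta \ip{\partial x, \partial y}$, so Lemma \ref{linalg} applies to
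$Z$.

The restriction of $S$ to $Z$ is pulled back from $H$, so its rank is at most
$m - 2 \dim V$. Its radical $R$ therefore has dimension at least $\dim V = \dim L/Z$. By
Lemma \ref{linalg} equality holds, so $\theta$ induces an isometry $Z/R \cong H$. As
$\dim V$ is even, the determinant is $(\eta' c)^m$.
\end{proof}

\begin{prop} \label{detsign}
Let $X$ be a smooth projective $k$-scheme of pure even dimension $n$. There is a sign
$\epsilon = \pm 1$ such that the intersection form on $H^n(X, \Q_\ell)$ has determinant
$\epsilon$ for every $\ell \neq p$.
\end{prop}
\begin{proof}
By spreading out and smooth proper base change one may assume that $k = \bar{\F}_p$.
Betti numbers are then independent of $\ell$ (\cite{WeilI}). Proceed by induction on $n$.
For $n = 0$ the form has an orthonormal basis, so suppose that $n \geq 2$ and that $X$ is
connected.

Choose a Lefschetz pencil of hypersurface sections of large degree, with axis $\Delta$.
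Let $f: X' \to \P^1$ be the resulting map from the blow-up of $X$ along $\Delta$, let $Y$
be a smooth fibre, and let $m$ be the number of singular fibres. The following facts
hold in every characteristic because $Y$ has odd dimension (XVII and XVIII,
\cite{SGA7}; \S\S$4$--$5$, \cite{WeilI}; \S$4$, \cite{WeilII}). The vanishing cycles are
conjugate up to sign. They span a nondegenerate subspace $V$ of $H^{n-1}(Y)$ whose
orthogonal complement is $H^{n-1}(X)$. The corresponding lisse sheaf $\mc{V}$ is tame,
and an element $\sigma$ of an inertia group acts by
$x \mapsto x + c\, t_\ell(\sigma) \ip{x, \delta} \delta$, where $t_\ell$ is the tame
character and the sign $c$ depends only on $n$.

The Euler characteristic of $Y$ is unbounded as the degree grows, while its Betti numbers
outside the middle dimension are fixed. So one may assume that $V \neq 0$, and then every
vanishing cycle is nonzero. It follows that $R^b f_\ast \Q_\ell$ is constant for
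$b \neq n - 1$, and that $R^{n-1} f_\ast \Q_\ell$ is the sum of $j_\ast \mc{V}$ and a
constant sheaf; here $j$ is the inclusion of the set of regular values. By the weak and
hard Lefschetz theorems every global section of these sheaves comes from a class on $X$,
so the Leray spectral sequence of $f$ degenerates.

The Leray filtration $F^2 \subset F^1 \subset H^n(X')$ thus has
\begin{displaymath}
F^2 \cong H^{n-2}(Y), \qquad F^1/F^2 \cong H^1(\P^1, j_\ast \mc{V}), \qquad
H^n(X')/F^1 \cong H^n(Y).
\end{displaymath}
It is multiplicative, so $F^2$ is orthogonal to $F^1$, and the form on $F^1/F^2$ is the
cup product up to a universal sign. The two outer terms have the same dimension. Lemma
\ref{linalg} gives
\begin{displaymath}
\det H^n(X') = \pm \det H^1(\P^1, j_\ast \mc{V}),
\end{displaymath}
with a sign depending only on $n$, $m$ and the Betti numbers of $X$ and $Y$.

Now lift the $m$ critical values to disjoint sections of $\P^1$ over the Witt vectors
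$W(k)$. Being tame, $\mc{V}$ extends with its pairing to the complement of these sections,
and it has the same local monodromy there (XIII, \S$2$, \cite{SGA1}). The cohomology of
this sheaf, with and without compact supports, is the same on the special fibre and on
the geometric generic fibre (Appendix to Th.\ finitude, \cite{SGA45}). The space
$H^1(\P^1, j_\ast \mc{V})$ is the image of $H^1_c$ in $H^1$, so it may be computed, with
its pairing, on the generic fibre. Embed $W(k)$ in $\C$, and take the chosen roots of
unity to be those corresponding to $\exp(2 \pi i/N)$. Positive loops about the punctures
then have $t_\ell = 1$, and the trace map is integration over $S^2$. The vanishing cycles
along the arcs $\rho_i$ span $V$, since $V$ has no invariants. Lemma \ref{thimbles} shows
that $\det H^n(X')$ is a sign independent of $\ell$.

Finally $H^n(X')$ is the orthogonal sum of $H^n(X)$ and $H^{n-2}(\Delta)$, the latter
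with the negative of its intersection form. The inductive hypothesis for $\Delta$
completes the proof.
\end{proof}

\begin{thm} \label{lattice}
Let $X$ be a variety of even dimension $n$. There is a unimodular lattice $M$ over $\Z$
with isometries
\begin{displaymath}
M \otimes \Z_\ell \cong H^n(X, \Z_\ell)/\mathrm{torsion}
\end{displaymath}
for all $\ell \neq p$. It may be taken to be an orthogonal sum either of copies of
$\ip{1}$ and $\ip{-1}$, or of hyperbolic planes.
\end{thm}
\begin{proof}
By Poincar\'e duality the right hand side is a unimodular $\Z_\ell$-lattice $H_\ell$. Its
rank $r$ is independent of $\ell$, and its determinant is the sign $\epsilon$ of
Proposition \ref{detsign}. One may assume that $r > 0$. For odd $\ell$ the rank and the
determinant classify unimodular lattices (Ch.\ $8$, \cite{Cassels}). If $p = 2$ it is
therefore enough to take $M = \ip{1, \dots, 1, \epsilon}$.

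Suppose $p$ is odd. It suffices to find $M$ with $M \otimes \Z_2 \cong H_2$, for then
$\det M = \epsilon$ because $-1$ is not a square in $\Z_2$. The lattice $H_2$ is either
diagonalizable, or a sum of hyperbolic planes and at most one even plane of determinant
$3$ (loc.\ cit.). In the second case the extra plane cannot occur, as
$\epsilon = \pm 1$. In the first case the diagonal entries may be taken among $\pm 1$ and
$\pm 5$, and an even number of them are $\pm 5$. For units $u$ and $v$ the form
$\ip{u, v}$ represents $u + 4v \equiv 5u \bmod 8$, so that
$\ip{u, v} \cong \ip{5u, 5v}$. The entries $\pm 5$ can thus be replaced in pairs by
entries $\pm 1$.
\end{proof}

\section{Cup products for surfaces and threefolds}

In this section cohomology has coefficients in $\Omega$. The varieties constructed do not
depend on $\ell$.

\subsection{A covering of a supersingular abelian surface}

Let $E$ be a supersingular elliptic curve over $k$. The ring $\End(E)$ is a maximal order
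in a quaternion division algebra over $\Q$, and it acts on the Lie algebra of $E$ through
a surjection onto $\F_{p^2}$. Choose $\alpha, \beta \in \End(E)$ such that $0$, $1$,
$\alpha$, $\beta$ have distinct images in $\F_{p^2}$ and $\alpha \notin \Z$. After adding
an element of $p\End(E)$ to $\beta$ one may assume that
$\alpha\beta \neq \beta\alpha$, so that $\alpha$ and $\beta$ generate the quaternion
algebra.

Put $I = \{0, 1, \alpha, \beta, \infty\}$, and for $r \in I$ define
$\lambda_r: E^2 \to E$ by
\begin{displaymath}
\lambda_r(x, y) = x + ry \quad (r \neq \infty), \qquad \lambda_\infty(x, y) = y.
\end{displaymath}
Each $\lambda_r$ is the first coordinate of an automorphism of $E^2$. For $r \neq s$ the
map $(\lambda_r, \lambda_s): E^2 \to E^2$ is an \'etale isogeny.

Let $e = 2$ if $p$ is odd and $e = 3$ if $p = 2$. Choose nonempty finite sets
$\Sigma_r \subset E$ whose cardinalities are distinct multiples of $e$, in such a way that
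no point lies on three of the divisors $D_r \deq \lambda_r^{-1}(\Sigma_r)$. This can be
done one set at a time, since two of the divisors meet in a finite set. Let $C_r \to E$
be a cyclic covering of degree $e$ with group $G_r$, branched exactly over $\Sigma_r$.
The genera of the curves $C_r$ are distinct and at least $2$.

Define $S$ to be the fibre product over $E^2$ of the five pullbacks
$S_r \deq \lambda_r^\ast C_r \cong C_r \times E$. Near any point at most two of these
coverings are branched, so $S$ is \'etale locally a product $C_r \times C_s$. Thus $S$ is
a smooth projective surface, and $G \deq \prod G_r$ acts on it with quotient $E^2$.

Write $U = H^1(E^2)$ and $U_r = \lambda_r^\ast H^1(E)$. Any two of the planes $U_r$ are
complementary in $U$. Decompose $H^1(C_r) = H^1(E) \oplus P_r$, where $P_r \neq 0$ is the
sum of the eigenspaces of the nontrivial characters of $G_r$, and put
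$V_r \deq U_r \oplus P_r$.

\begin{lem} \label{hone}
The surface $S$ is connected, and $H^1(S) = U \oplus \bigoplus_r P_r$.
\end{lem}
\begin{proof}
Decompose the direct image of the constant sheaf under $S \to E^2$ according to the
characters $\chi = (\chi_r)$ of $G$. Call $\{r : \chi_r \neq 1\}$ the \emph{support} of
$\chi$. The $\chi$-summand is the extension by zero of a lisse sheaf on the complement of
the divisors $D_r$ with $r$ in the support. If the support has at least two elements then
this complement is affine, because $D_r + D_s$ is ample for $r \neq s$. Its compactly
supported cohomology then vanishes in degrees $0$ and $1$, by Artin's theorem and
duality. The characters supported in $\{r\}$ compute the cohomology of $C_r \times E$, and
the result follows from the K\"unneth formula.
\end{proof}

The subspaces $V_r$ can be read off from the cup product, as they would be over $\C$ by
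the theorem of Castelnuovo and de Franchis:

\begin{lem} \label{resonance}
A nonzero class $v \in H^1(S)$ satisfies $v \cup w = 0$ for some $w \notin \Omega v$ if
and only if $v$ lies in one of the subspaces $V_r$.
\end{lem}
\begin{proof}
The space $V_r$ is the image of $H^1(C_r)$, and $C_r$ has genus at least $2$. So the
condition is sufficient.

Conversely let $v \cup w = 0$ with $v$ and $w$ independent. Write $v = v' + \sum v_r$ and
$w = w' + \sum w_r$ with $v', w' \in U$ and $v_r, w_r \in P_r$. The maps from $S$ to
$E^2$, to $S_r$ and to $C_r \times C_s$ are surjective, hence injective on cohomology.
Sort the terms of $v \cup w$ by the supports of their characters. The products $v_r w_r$
come from $H^2(C_r)$ and are $G$-invariant, and $U_r P_r = 0$ because $G_r$ acts trivially
on $H^2(C_r)$. The invariant part gives
\begin{equation} \label{invpart}
v' w' + \textstyle\sum_r v_r w_r = 0.
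\end{equation}
By the K\"unneth formula, the part with support $\{r\}$ gives
$v' \otimes w_r = w' \otimes v_r$ in $(U/U_r) \otimes P_r$, and the part with support
$\{r, s\}$ gives $v_s \otimes w_r = w_s \otimes v_r$ in $P_s \otimes P_r$. Together these
say that for every $r$
\begin{equation} \label{rpart}
v \otimes w_r = w \otimes v_r \quad \text{in } (H^1(S)/V_r) \otimes P_r.
\end{equation}

If all $v_r$ and $w_r$ vanish then (\ref{invpart}) says that $v \wedge w = 0$ in
$H^2(E^2) = \Lambda^2 U$, which is excluded. If $v_r$ and $w_r$ are independent for some
$r$ then (\ref{rpart}) shows that $v, w \in V_r$.

In the remaining case one may change the basis of the plane spanned by $v$ and $w$ so that
$w_r = 0$ and $v_r \neq 0$ for some $r$. Then (\ref{rpart}) gives $w \in V_r$, so
$w \in U_r$ and all $w_s$ vanish. If $v_s \neq 0$ for some $s \neq r$ then likewise
$w \in U_s$, which is impossible. Finally (\ref{invpart}) gives
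$v' \in \Omega w \subset U_r$. So the whole plane lies in $V_r$.
\end{proof}

\begin{prop} \label{surface}
There is no rational structure on $H^1(S)$ for which the set of pairs $(v, w)$ with
$v \cup w = 0$ is stable.
\end{prop}
\begin{proof}
Suppose there is one. By Lemma \ref{resonance} the union of the $V_r$ is stable. The $V_r$
are the maximal linear subspaces of this union and they have distinct dimensions, so each
is stable. Hence so is
\begin{displaymath}
U_r = V_r \cap \textstyle\sum_{s \neq r} V_s.
\end{displaymath}
Now $U = U_0 \oplus U_\infty$, and for $r \neq \infty$ the plane $U_r$ is the graph of the
map $g_r: U_0 \to U_\infty$ sending $\pr_1^\ast \xi$ to $\pr_2^\ast r^\ast \xi$. Each
$g_r$ therefore commutes with $\Aut(\Omega)$. So do $g_1^{-1} g_\alpha$ and
$g_1^{-1} g_\beta$, which are the operators $\alpha^\ast$ and $\beta^\ast$ on
$U_0 \cong H^1(E)$. These generate a division algebra of dimension $4$ over $\Q$, while
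$U_0$ has dimension $2$. This contradicts Lemma \ref{serre}.
\end{proof}

\subsection{A blown-up Kummer threefold}

Let $K$ be an imaginary quadratic field in which $p$ splits as
$\mathfrak{p}\bar{\mathfrak{p}}$, and write $\mathfrak{p}^h = (\varpi)$ for some
$h \geq 1$. Then $\pi = \varpi^2 \bar{\varpi}$ is a Weil number for the field with
$p^{3h}$ elements, and each of its powers generates $K$. By the theorem of Honda and Tate
(\cite{Tate}) it determines an absolutely simple abelian threefold. Let $A$ be the base
change of this threefold to $k$. The algebra $D = \End(A) \otimes \Q$ is a central
division algebra of degree $3$ over $K$, with invariants $2/3$ and $1/3$ at the places
above $p$.

Products of three classes of degree two on a threefold will be regarded as scalars.

\begin{lem} \label{pfaffian}
The space $\NS(A)_\Q$ has dimension $9$, and $a^3 \neq 0$ for all its nonzero elements.
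Put $N = \NS(A) \otimes \Omega$. There is a decomposition $H^2(A) = N \oplus N'$ with
$\dim N' = 6$ which has the following properties.
\begin{enumerate}
\item[(a)] One has $NNN' = 0$ and $N'N'N' = 0$.
\item[(b)] For $a \in N$ let $q_a$ be the bilinear form $(t, t') \mapsto att'$ on $N'$.
The map $a \mapsto q_a$ is injective, and $q_a$ is nondegenerate exactly when
$a^3 \neq 0$. In that case $\tr(q_a^{-1} q_y) = 6 a^2 y/a^3$ for all $y \in N$.
\item[(c)] If $a^3 \neq 0$ then the line spanned by the functional $y \mapsto a^2 y$ on
$N$ determines the line $\Omega a$. These functionals span the dual of $N$.
\item[(d)] The cubic form $a^3$ on $N$ is irreducible.
\item[(e)] For $0 \neq x \in H^2(A)$ the form $(y, z) \mapsto xyz$ on $H^2(A)$ has rank at
least $6$.
\end{enumerate}
\end{lem}
\begin{proof}
Regard classes in $H^2(A)$ as alternating forms on the Tate module tensored with $\Omega$,
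and fix a polarization $\theta$. The classes in $\NS(A)_\Q$ are the forms
$\theta(x, \delta y)$ with $\delta \in D$ fixed by the Rosati involution, and
$\NS(A) \otimes \Omega$ injects into $H^2(A)$ (\S\S$19$--$21$, \cite{Mumford}). The
involution is positive, so it induces complex conjugation on $K$, and its fixed space has
dimension $9$. A nonzero $\delta$ is invertible, so the corresponding form is
nondegenerate and has nonzero cube.

The two eigenspaces of $K$ on the Tate module have dimension $3$. They are isotropic for
$\theta$ and are preserved by $D$. So if $H^1(A) = W \oplus W'$ is the dual decomposition,
then $N \subset W \otimes W'$, and equality holds by dimension. Put
$N' = \Lambda^2 W \oplus \Lambda^2 W'$. A product of three classes vanishes unless it has
bidegree $(3, 3)$ in $W$ and $W'$, and this gives (a).

Choose bases of $W$ and $W'$, and give $\Lambda^2 W$ and $\Lambda^2 W'$ the dual bases
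with respect to the wedge product. Elements of $N$ become $3 \times 3$ matrices. Up to
nonzero constants, $a^3$ is $\det a$ and the matrix of $q_a$ is
\begin{displaymath}
\begin{pmatrix} 0 & a \\ a^t & 0 \end{pmatrix}.
\end{displaymath}
For invertible $a$ it follows that $3 a^2 y/a^3 = \tr(a^{-1} y)$ and
$\tr(q_a^{-1} q_y) = 2 \tr(a^{-1} y)$. This proves (b), (c) and (d).

For (e), choose a basis $f_1, \dots, f_6$ of $H^1(A)$ such that $x - f_1 \wedge f_2$
involves only $f_3, \dots, f_6$. The form is nondegenerate on the second exterior power of
the span of $f_3, \dots, f_6$.
\end{proof}

Let $Y = A/\pm 1$, and let $Y^\circ$ be the smooth open subset which is the image of the
complement of $A[2]$. Choose a projective resolution $X_0 \to Y$ which is an isomorphism
over $Y^\circ$. If $p$ is odd, take the blow-up of the $64$ singular points, whose
exceptional fibres are projective planes. If $p = 2$, such a resolution exists by the
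theorem of Cossart and Piltant for quasi-projective threefolds (\cite{CP}).

\begin{lem} \label{simplyconn}
The variety $X_0$ is simply connected.
\end{lem}
\begin{proof}
Let $X_0' \to X_0$ be a connected finite \'etale Galois covering. By purity and the
theorem of Serre and Lang, a component of its pullback to the complement of $A[2]$ extends
to an \'etale isogeny $\phi: A' \to A$. Let $G$ be the group of transformations
$x \mapsto \pm x + v$ of $A'$ with $v \in \ker \phi$, so that $A'/G = Y$. Over $Y^\circ$
the covering $X_0'$ agrees with $A'/G_0$ for a normal subgroup $G_0$. The involutions
$\tau: x \mapsto -x + v$ generate $G$, so it suffices to show that they lie in $G_0$.

Such a $\tau$ has a fixed point $b$, whose stabilizer is $\{1, \tau\}$. Let $\mc{O}$ be
the henselian local ring of $A'$ at $b$. Then $\mc{O}^\tau$ is a henselian local ring of
$Y$; put $Z_0 = X_0 \times_Y \Spec \mc{O}^\tau$. Suppose $\tau \notin G_0$. The
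normalization $Z$ of $Z_0$ in the fraction field of $\mc{O}$ is then a component of the
pullback of $X_0'$. So $Z$ is a connected \'etale double covering of $Z_0$.

For odd $p$ this is impossible, because $Z_0$ is proper over a henselian base with closed
fibre $\P^2$. For $p = 2$, note that $Z \to \Spec \mc{O}$ is a projective birational
morphism of excellent regular schemes. The higher direct images of the structure sheaf
under such a morphism vanish ($1.1$, \cite{CR}), so the Hochschild--Serre spectral
sequence gives $H^i(Z_0, \mc{O}_{Z_0}) = H^i(\Z/2, \mc{O})$. The constants $k$ are an
equivariant direct summand of $\mc{O}$, so this group is nonzero for every $i$. That is
absurd, since $Z_0$ is noetherian of finite dimension.
\end{proof}

One has $H^2(Y) = H^2(Y^\circ) = H^2(A)$, and the kernel $J$ of
$H^2(X_0) \to H^2(Y^\circ)$ is spanned by the classes of the exceptional divisors. These
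divisors map to points of $Y$. Hence
\begin{displaymath}
H^2(X_0) = H^2(A) \oplus J, \qquad H^2(A) \cdot J = 0.
\end{displaymath}
Triple products of classes from $H^2(A)$ are halved on $X_0$, which does not affect Lemma
\ref{pfaffian}.

Choose ample classes $a_1, \dots, a_9$ on $A$ which form a basis of $N$, and such that the
functionals $\gamma_i(y) \deq a_i^2 y$ form a basis of the dual of $N$. This is possible
since both conditions are nonempty and Zariski open, and the ample classes are Zariski
dense in $N$. After passing to multiples one may assume that each $a_i$ is the class of a
very ample line bundle on $Y$.

Fix distinct integers $m_1, \dots, m_9$ greater than $\max(1, \dim J)$. By Bertini's
theorems there are pairwise disjoint smooth connected curves
$\Gamma_{ij} \subset Y^\circ$, for $1 \leq j \leq m_i$, such that $\Gamma_{ij}$ is the
intersection of two divisors belonging to the $i$th line bundle. Define $X$ to be the
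blow-up of $X_0$ along all these curves. It is simply connected by Lemma
\ref{simplyconn}, and
\begin{displaymath}
H \deq H^2(X) = N \oplus N' \oplus J \oplus \textstyle\bigoplus_{i,j} \Omega E_{ij},
\end{displaymath}
where the $E_{ij}$ are the new exceptional classes. Let $u_{ij}$ be the coordinate of
$E_{ij}$. Extend $\gamma_i$ by zero on the summands other than $N$, and identify the dual
$J^\ast$ with the functionals vanishing on the summands other than $J$. Distinct $E_{ij}$
have product zero. For $y, z \in H^2(X_0)$ the formulas for a blow-up, together with Lemma
\ref{pfaffian}(a), give
\begin{equation} \label{blowup}
E_{ij} y z = 0, \qquad E_{ij}^2 y = -\gamma_i(y), \qquad E_{ij}^3 = -d_i,
\end{equation}
where $d_i = 2 a_i^3 \neq 0$ is the degree of the normal bundle of $\Gamma_{ij}$.

For $v \in H$ let $Q_v$ be the quadratic form $z \mapsto v z^2$. By the hard Lefschetz
theorem and duality, $Q_v = 0$ only for $v = 0$. Call $v$ \emph{special} if $Q_v$ has rank
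$2$ and $v^3 \neq 0$.

\begin{lem} \label{special}
The special vectors outside $J$ are exactly the nonzero multiples of the classes $E_{ij}$.
\end{lem}
\begin{proof}
Write $v = x + s + \sum t_{ij} E_{ij}$ with $x \in H^2(A)$ and $s \in J$. The restriction
of $Q_v$ to $H^2(A)$ is $y \mapsto x y^2$. If $v$ is special then $x = 0$ by Lemma
\ref{pfaffian}(e). For $x = 0$, completing squares in (\ref{blowup}) gives
\begin{displaymath}
Q_v = Q_s - \sum_{i,j} t_{ij} d_i \Big(u_{ij} + \frac{\gamma_i}{d_i}\Big)^2
 + \sum_i \frac{\sum_j t_{ij}}{d_i}\, \gamma_i^2.
\end{displaymath}
The form $Q_s$ involves only $J^\ast$, and the functionals $u_{ij}$ and $\gamma_i$ are
independent modulo $J^\ast$. Therefore
\begin{displaymath}
\rank Q_v = \rank Q_s + \#\{(i, j) : t_{ij} \neq 0\}
 + \#\{i : \textstyle\sum_j t_{ij} \neq 0\}.
\end{displaymath}
If $v \notin J$, this is $2$ exactly when $s = 0$ and $v$ is a multiple either of some
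$E_{ij}$ or of some $E_{ij} - E_{ij'}$. The cube is nonzero in the first case and zero in
the second.
\end{proof}

\begin{prop} \label{threefold}
There is no rational structure on $H^2(X)$ for which the line spanned by the cubic form
$z \mapsto z^3$ is stable.
\end{prop}
\begin{proof}
Suppose there is one. After multiplying by a constant, one may assume that the triple
product commutes with $\Aut(\Omega)$. Any subspace defined intrinsically in terms of the
triple product is then stable.

For a special vector $v$, let $I(v)$ be the plane of functionals $z \mapsto vyz$ with
$y \in H$. One has $I(v) \subset J^\ast$ if $v \in J$, and $I(E_{ij})$ is spanned by
$u_{ij}$ and $\gamma_i$. For a nonzero functional $\lambda$, let $\Sigma(\lambda)$ be the
span of the special vectors $v$ with $\lambda \in I(v)$. By Lemma \ref{special} there are
three possibilities. If $\lambda \in J^\ast$ then $\Sigma(\lambda) \subset J$. If
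$\lambda$ is a multiple of $\gamma_i$ then $\Sigma(\lambda)$ is the span of the $E_{ij}$
with this $i$, and has dimension $m_i$. Otherwise $\Sigma(\lambda)$ has dimension at most
one. By the choice of the $m_i$, each line $\Omega \gamma_i$ is stable, and so is the span
of all the $E_{ij}$.

The vectors $z$ with $E_{ij} z H = 0$ for all $i$ and $j$ form the common kernel of the
$u_{ij}$ and the $\gamma_i$, which is $N' \oplus J$. So this subspace is stable. The
triple product on it vanishes as soon as one factor lies in $N'$. On $J$ it has no
radical, since $sJJ = 0$ implies $Q_s = 0$ for $s \in J$. Thus $N'$ is the radical of the
triple product on $N' \oplus J$, and $N'$ is stable.

Consider the equivariant map which sends $v \in H$ to the form $(t, t') \mapsto vtt'$ on
$N'$. It is $a \mapsto q_a$ on $N$, and it vanishes on the other summands. Its image
$\mc{Q} = \{q_a : a \in N\}$ is therefore a stable space of forms, and the $\gamma_i$
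descend to functionals on $\mc{Q}$ which span stable lines.

Let $\sigma \in \Aut(\Omega)$, and write $\sigma(q_{a_i}) = q_b$ with $b \in N$. This form
is nondegenerate. By Lemma \ref{pfaffian}(b) the functional
$q \mapsto \tr(q_{a_i}^{-1} q)$ on $\mc{Q}$ is a multiple of $\gamma_i$. So is its
transform $q \mapsto \tr(q_b^{-1} q)$ under $\sigma$. Parts (b) and (c) of that Lemma now
show that $b$ is a multiple of $a_i$.

It follows that $\sigma$ multiplies each of the operators
\begin{displaymath}
\phi_i \deq q_{a_1}^{-1} q_{a_i} \in \End_\Omega(N')
\end{displaymath}
by a scalar. The trace of $\phi_i$ is $6 a_1^2 a_i/a_1^3$. This is a positive rational
number, so it is fixed by $\sigma$ and the scalar is $1$. Thus the operators
$q_{a_1}^{-1} q_a$ with $a \in \NS(A)_\Q$ all commute with $\Aut(\Omega)$. By Lemma
\ref{pfaffian} they form a $\Q$-vector space of dimension $9$ whose nonzero elements are
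invertible. As $\dim N' = 6$, this contradicts Lemma \ref{serre}.
\end{proof}

\section{Applications to \'etale homotopy theory}

To pass from lattices to spaces one uses the inverse limit of a completed homotopy type
(\S$3$, \cite{Sullivan}; \S$3.4$, \cite{Lurie}). Let $X$ be a simply connected variety.
The limit $Z_{(\ell)}$ of $T(X)^\ell$ is a simply connected space whose homotopy groups
are finitely generated $\Z_\ell$-modules, and its cohomology with coefficients in finite
$\ell$-groups is that of $X$. The limit of $T(X)^{p'}$ is the product of the spaces
$Z_{(\ell)}$ for $\ell \neq p$. The next argument is a completed version of the usual
homotopy classification of simply connected $4$-manifolds.

\begin{prop} \label{fourmfd}
Let $X$ be a simply connected surface. Then $T(X)^{p'}$ is weakly equivalent to $Y^{p'}$,
where $Y$ is a connected sum either of copies of $\C\P^2$ and $\overline{\C\P}{}^2$, or of
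copies of $S^2 \times S^2$.
\end{prop}
\begin{proof}
The groups $H^1(X, \Z/\ell^r)$ vanish, and by duality so do the groups
$H^3(X, \Z/\ell^r)$. Hence $H^2(X, \Z_\ell)$ is free and $H^2(X, \Z/\ell^r)$ is its
reduction. Its rank is positive because $X$ is projective. Let $Y$ be the connected sum
whose intersection form is the lattice $M$ of Theorem \ref{lattice}.

Fix $\ell$, and put $Z = Z_{(\ell)}$ and $K = K(\pi_2 Z, 2)$. The $\Z_\ell$-module
$\pi_2 Z$ is free and dual to $H^2(X, \Z_\ell)$. An isometry
$H^2(X, \Z_\ell) \cong H^2(Y, \Z_\ell)$ thus determines a map $Y \to K$. Let
$B = \pi_3 Z$. The space $K$ is the $\ell$-completion of a product of copies of
$\C\P^\infty$, so
\begin{displaymath}
H^4(K, B) = \mathrm{Sym}^2 H^2(K, \Z_\ell) \otimes_{\Z_\ell} B.
\end{displaymath}
The maps from this group to $H^4(Z, B) \cong B$ and to $H^4(Y, B) \cong B$ are both given
by the intersection form, so they have the same kernel. The first Postnikov invariant of
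$Z$ vanishes on $Z$, and therefore it vanishes on $Y$. There are no further obstructions
since $Y$ has dimension $4$, so $Y \to K$ lifts to a map $Y \to Z$.

This map is an isomorphism on $H^2(-, \F_\ell)$. Products of classes of degree two
generate $H^4$ on both sides, so it is an isomorphism on all of $H^\ast(-, \F_\ell)$.
Letting $\ell$ vary, one obtains a map $Y \to T(X)^{p'}$ of simply connected pro-objects
which is an isomorphism on $\F_\ell$-cohomology for every $\ell \neq p$. It induces a weak
equivalence of $p'$-completions by ($4.3$, \cite{AM}).
\end{proof}

All the entries of the table in the Introduction can now be justified.

\begin{thm} \label{mainthm}
Let $k$ be an algebraically closed field of characteristic $p > 0$.
\begin{enumerate}
\item[(1)] Every smooth projective curve and every simply connected smooth projective
surface over $k$ has the prime-to-$p$ \'etale homotopy type of a closed smooth manifold.
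\item[(2)] For each $n \geq 2$ there is a smooth projective variety of dimension $n$ over
$k$ whose pro-$\ell$ fundamental group is not the pro-$\ell$ completion of a finitely
generated group for any $\ell \neq p$.
\item[(3)] For each $n \geq 3$ there is a simply connected smooth projective variety of
dimension $n$ over $k$ whose cohomology algebra with coefficients in $\bar{\Q}_\ell$ is
not defined over $\Q$ for any $\ell \neq p$. For $n \geq 5$ it may be taken to be
rational.
\end{enumerate}
The varieties in (2) and (3) are not topological at any $\ell \neq p$.
\end{thm}
\begin{proof}
Curves lift to characteristic zero, so they are covered by ($12.9$--$12.13$, \cite{AM}).
The rest of (1) is Proposition \ref{fourmfd}.

For (2) take $S \times \P^{n-2}$, with $S$ the surface of Proposition \ref{surface}. It
has the same fundamental group as $S$, and Lemma \ref{heis} applies.

For (3) take $X \times \P^{n-3}$, with $X$ the threefold of Proposition \ref{threefold}.
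Suppose that its cohomology algebra is defined over $\Q$, and let $h$ be the hyperplane
class. The $n$th power map on $H^2$ is a form of degree $n$ which spans a stable line. Up
to a nonzero constant it is
\begin{displaymath}
z + th \mapsto F(z)\, t^{n-3}, \qquad z \in H^2(X),
\end{displaymath}
where $F(z) = z^3$. The cubic $F$ is irreducible, since its restriction to $N$ is
irreducible by Lemma \ref{pfaffian}(d). By unique factorization the line spanned by $F$ is
stable, and for $n > 3$ so is the hyperplane $H^2(X)$ defined by $t = 0$. This contradicts
Proposition \ref{threefold}.

For a rational example, embed $S$ in $\P^5$ and let $X'$ be the blow-up of $\P^5$ along
$S$. Let $i$ be the inclusion of the exceptional divisor, $g$ its projection to $S$, and
$\xi$ the class of the restriction of its divisor class to itself. The exceptional divisor
is a $\P^2$-bundle. So $i_\ast g^\ast: H^1(S) \to H^3(X')$ is bijective, and the map
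$H^2(S) \to H^6(X')$ given by $u \mapsto i_\ast(\xi \cdot g^\ast u)$ is injective. One has
\begin{displaymath}
i_\ast g^\ast v \cup i_\ast g^\ast w = i_\ast(\xi \cdot g^\ast(v \cup w)).
\end{displaymath}
Two classes in $H^3(X' \times \P^{n-5}) = H^3(X')$ therefore have product zero exactly
when the corresponding classes in $H^1(S)$ do. By Proposition \ref{surface} the cohomology
algebra of the simply connected rational variety $X' \times \P^{n-5}$ is not defined over
$\Q$.

The last statement follows from Lemma \ref{necessary}.
\end{proof}

Since the obstruction lies in the completed homotopy type, it cannot be removed by
changing the variety within that type:

\begin{cor}
Let $X$ be one of the varieties in parts (2) and (3) of Theorem \ref{mainthm}. Let $X'$ be
a smooth proper connected $k$-scheme such that $T(X')^\ell$ is weakly equivalent to
$T(X)^\ell$ for some $\ell \neq p$. Then $X'$ is not the special fibre of a smooth proper
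scheme over a discrete valuation ring of characteristic zero. This applies in particular
if $X'$ is a smooth proper deformation of $X$, or is related to $X$ by a universal
homeomorphism.
\end{cor}
\begin{proof}
Given such a lifting, ($12.9$--$12.13$, \cite{AM}) would make $T(X')^\ell$ weakly
equivalent to the completion of a compact complex manifold, so $X$ would be topological at
$\ell$. The pro-$\ell$ type is constant in connected smooth proper families by the same
results, and a universal homeomorphism induces an equivalence of \'etale sites.
\end{proof}

\end{document}
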